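\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Mas}{\operatorname{Mas}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
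\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}

\title[P\'olya's inequalities for systems]{The Maslov Index and P\'olya's Inequalities\\ for Elliptic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{P\'olya's conjecture, elliptic systems, linear elasticity, Morse index, Maslov index, Toeplitz operators}

\begin{abstract}
We prove P\'olya's eigenvalue inequalities for self-adjoint strongly elliptic second order systems with constant coefficients on simply connected planar domains. For a pair of self-adjoint operators with trace class commutator, we express the index of a first order boundary value problem as a Maslov index along a family of shrinking domains, and we compute the mean of this index over a circle of reference planes. Applied to Toeplitz operators built from the symbol of the system, these results bound the Morse index by the Weyl term, from above for the Dirichlet condition and from below for the natural boundary condition. In particular, both halves of P\'olya's conjecture hold on these domains for planar elasticity, with arbitrary anisotropy. The Dirichlet inequality is also obtained for the three dimensional Lam\'e and Stokes operators on prisms.
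\end{abstract}

\maketitle

\section{Introduction}

P\'olya's conjecture \cite{P54} states that the leading term in Weyl's law is a one-sided bound at every energy. For the Laplacian on a planar domain $\Omega$ it reads
\begin{equation}\label{polya}
N^D_\Omega(\lambda)\le\frac{|\Omega|}{4\pi}\,\lambda\le N^N_\Omega(\lambda),\qquad\lambda>0,
\end{equation}
where $N^D_\Omega(\lambda)$ counts the Dirichlet eigenvalues not exceeding $\lambda$, and $N^N_\Omega(\lambda)$ counts the Neumann eigenvalues below $\lambda$. The conjecture was proved for tiling domains in \cite{P61,K66} and for the disk in \cite{FLPS}. Very recently, Tang and Wang \cite{TW} proved the Dirichlet inequality, in the strict form, for all bounded simply connected planar domains, and announced the Neumann inequality for the Lipschitz ones.

Weyl's law also holds for elliptic systems. The classical example is the system of elasticity \cite{W15}; see \cite{CFLV} for the second term and further references. Much less is known about the analogue of \eqref{polya} in this setting. P\'olya's argument applies to domains that tile the plane by translations. The method of Berezin, Li--Yau and Kr\"oger \cite{B72,LY83,Kr92} extends beyond the Laplacian, see \cite{LP85,La97}, but in the plane it loses a factor of two. Nor does the problem reduce to the scalar one. Pressure and shear waves are coupled by the boundary, and even on a disk the counting function of an isotropic body can exceed the sum of the two corresponding scalar counting functions, see Remark \ref{rem:disk}. To our knowledge, the analogue of \eqref{polya} on general simply connected domains has been open already for the isotropic Lam\'e operator.

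The aim of this paper is to prove it for all strongly elliptic self-adjoint systems of second order with constant coefficients. We follow the strategy used by Latushkin, Sukhtayev and Sukhtaiev \cite{LSS} in their version of the Morse--Smale theorem \cite{S65}. There, the domain is shrunk to a point, and a Morse index is identified with the Maslov index of the resulting path of Lagrangian planes by means of a homotopy in a rectangle of parameters. Our planes, however, do not consist of boundary values of solutions. They are the graphs of the monodromy operators of an ordinary differential equation on the boundary curve. With this choice the Maslov index only bounds the Morse index, but its mean value can be computed exactly.

Let $X_1,X_2$ be bounded self-adjoint operators in a Hilbert space $\cH$ such that $K=i[X_1,X_2]$ is of trace class, and put $\nabla_j=-i\partial_j-X_j$. We shrink a smooth simply connected domain $\Omega$ through a family $\Omega_t$, $0\le t\le1$. Parallel transport around $\partial\Omega_t$ gives unitary operators $Y_t$ with $Y_0=I$. Let $\Mas_\alpha$, $0<\alpha<2\pi$, be the Maslov index of their graphs relative to the graph of $e^{i\alpha}I$. Its crossings are the values of $t$ for which the transport equation on $\partial\Omega_t$ has a nontrivial solution that is quasi-periodic with phase $-\alpha$. Two reference planes are compared in Figure 1. Our abstract result, Theorem \ref{thm:abs}, contains the formulas
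\begin{align}
\ind(\nabla_2\pm i\nabla_1)&=\pm\Mas_\alpha,\label{intro1}\\
\frac1{2\pi}\int_0^{2\pi}\Mas_\alpha\,d\alpha&=\frac{|\Omega|}{2\pi}\tr K.\label{intro2}
\end{align}
The operators in \eqref{intro1} act in $\Omega$ and carry spectral boundary conditions that depend on $\alpha$.

\begin{figure}[h]
\begin{picture}(170,105)(0,0)
\put(10,15){\vector(1,0){150}}
\put(10,15){\vector(0,1){85}}
\put(162,13){\tiny phase}
\put(13,96){\tiny $t$}
\put(3,78){\tiny $1$}
\put(3,13){\tiny $0$}
\put(50,15){\line(0,1){65}}
\put(120,15){\line(0,1){65}}
\put(50,80){\line(1,0){70}}
\put(48,6){\tiny $\alpha$}
\put(118,6){\tiny $\beta$}
\put(50,35){\circle*{4}}
\put(50,52){\circle*{4}}
\put(50,68){\circle*{4}}
\put(120,60){\circle*{4}}
\put(72,80){\circle*{4}}
\put(100,80){\circle*{4}}
\put(23,45){\tiny $\Mas_\alpha$}
\put(125,45){\tiny $\Mas_\beta$}
\put(54,87){\tiny eigenvalues of $Y_1$}
\put(63,19){\tiny no crossings}
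\end{picture}
\caption{}
\end{figure}

The main application concerns an $m\times m$ Hermitian symbol $a(\xi)=A(\xi)+B(\xi)+V$, $\xi\in\R^2$. Here $A$ is a quadratic form with $A(\xi)>0$ for $\xi\ne0$, $B$ is linear, and $V$ is constant. Put
\begin{equation}\label{ids}
\cN(\lambda)=\frac1{4\pi^2}\int_{\R^2}n_-\big(a(\xi)-\lambda\big)\,d\xi,\qquad
\lambda_*=\inf_{\xi\in\R^2}\max\Spec\big(a(\xi)\big).
\end{equation}
Thus $\cN$ is the integrated density of states of $a(D)$. We construct Toeplitz operators $X_1,X_2$ with $\tr K=2\pi\cN(\lambda)$, and deduce from \eqref{intro1} that every $\Mas_\alpha$ is an upper bound for the Morse index of the Dirichlet realization of $a(D)-\lambda$. A finite rank extension of the same pair gives a lower bound for the natural boundary condition. By \eqref{intro2}, we arrive at the following statement, see Theorems \ref{thm:D} and \ref{thm:N}:

{\em If $\Omega$ is a simply connected planar domain of finite area, then
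\begin{equation}\label{introD}
N^D_\Omega(\lambda)\le|\Omega|\,\cN(\lambda)\quad\text{for all }\lambda\ge\lambda_*.
\end{equation}
If, in addition, $\Omega$ is bounded and Lipschitz, and $a=A$ is the symbol of a nonnegative energy density, then
\begin{equation}\label{introN}
N^N_\Omega(\lambda)\ge|\Omega|\,\cN(\lambda)\quad\text{for all }\lambda>0.
\end{equation}}

For $a=A$ one has $\lambda_*=0$, so that both inequalities hold at all energies, and they are sharp by Weyl's law. This covers clamped and free elastic bodies with any anisotropy (Corollary \ref{cor:el}). The lower order terms allowed in \eqref{introD} enable us to treat the Lam\'e and Stokes operators on three dimensional prisms (Theorem \ref{thm:prism}). We do not treat multiply connected domains or, for general symbols, energies below $\lambda_*$, and we do not discuss strictness.

The closest earlier work is \cite{TW}. The idea of a unitary transport along the boundary whose total phase is the Weyl term is due to Tang and Wang, and Lemma \ref{lem:transport} is their computation in a general setting. Their transport is generated by the unilateral shift, which comes from the factorization $\Delta=4\partial\bar\partial$, and it is linked to the spectrum through the poles of the Dirichlet-to-Neumann map. The new points here are the construction of the transport for an arbitrary system (Lemma \ref{lem:pair}) and the identity of Lemma \ref{lem:key}, which together with \eqref{intro1} yields both inequalities. We also borrow from several classical sources. The relations in Lemma \ref{lem:pair} are of the type studied in the theory of operator vessels \cite{LKMV}, and the trace formula there is of Helton--Howe type \cite{HH}. The boundary conditions in \eqref{intro1} are those of Atiyah, Patodi and Singer \cite{APS}. The use of a $\bar\partial$-problem with a curvature term goes back to \cite{H65}.

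{\bf Notations.} Scalar products $\langle\cdot,\cdot\rangle$ are linear in the first argument, and $|\cdot|$ is the norm in $\C^m$ or $\cH$. Bounded and trace class operators form the spaces $\cB(\cH)$ and $\cB_1(\cH)$. We write $n_-(M)$ for the number of negative eigenvalues of a Hermitian matrix $M$. The Morse index $\Mor(q)$ of a Hermitian form $q$ is the supremum of the dimensions of the subspaces on which $q$ is negative definite. We identify $\R^2$ with $\C$, denote the unit disk by $\bD$, and put $\bT=\R/2\pi\Z$, $D_j=-i\partial_j$. For $y\in\R^2$ and a pair of operators $X_1,X_2$ we set $X(y)=y_1X_1+y_2X_2$. For a pair of vectors $\eta=(\eta_1,\eta_2)$ we set $\omega(\eta)=2\Im\langle\eta_2,\eta_1\rangle$. The results quoted in the proofs are collected in Appendix \ref{app}.

\section{Abstract results}

\subsection{The Maslov index of a unitary path.}
Let $\cH$ be a separable complex Hilbert space.

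\begin{hypothesis}\label{hyp:Y}
The operators $Y_t$, $0\le t\le1$, are unitary in $\cH$ and satisfy $Y_0=I$, $\dot Y_t=iQ_tY_t$, where $Q_t=Q_t^*$ is a continuous function with values in $\cB_1(\cH)$.
\end{hypothesis}

Then $Y_t-I\in\cB_1(\cH)$. So $Y_t$ has an orthonormal basis of eigenvectors, and its spectrum can accumulate only at $1$. For $0<\alpha<\beta<2\pi$, let $k(t,\alpha,\beta)$ be the number of eigenvalues $e^{i\vartheta}$ of $Y_t$ with $\alpha\le\vartheta<\beta$, counted with multiplicity.

The graphs of $Y_t$ and $e^{i\alpha}I$ form a Fredholm pair of Lagrangian planes in $\cH\oplus\cH$, equipped with the form $\Im\langle x_1,y_1\rangle-\Im\langle x_2,y_2\rangle$. The Maslov index of such a path is a spectral flow, see \cite{BF} and \cite[Section 2.1]{LSS}. We count it with complex multiplicities.

\begin{definition}\label{def:mas}
Let $0<\alpha<2\pi$. Choose $0=t_0<\dots<t_N=t$ and $\beta_j\in(\alpha,2\pi)$ such that $e^{i\beta_j}\notin\Spec(Y_s)$ for $t_{j-1}\le s\le t_j$. We put
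\[
\Mas_\alpha(t)=\sum_{j=1}^N\big(k(t_j,\alpha,\beta_j)-k(t_{j-1},\alpha,\beta_j)\big),\qquad\Mas_\alpha=\Mas_\alpha(1).
\]
\end{definition}

Let $\arg_\alpha$ be the branch of the argument with values in $[\alpha-2\pi,\alpha)$. It vanishes at $1$ and is smooth near $1$, so $\arg_\alpha Y_t\in\cB_1(\cH)$.

\begin{lemma}\label{lem:mas}
Assume Hypothesis \ref{hyp:Y}, and let $\Theta(t)=\int_0^t\tr Q_s\,ds$. Then
\begin{equation}\label{masf}
2\pi\Mas_\alpha(t)=\Theta(t)-\tr\arg_\alpha Y_t.
\end{equation}
The function $\Mas_\alpha(\cdot)$ is constant on every interval on which $e^{i\alpha}\notin\Spec(Y_t)$, and
\begin{align}
\Mas_\alpha(t)-\Mas_\beta(t)&=k(t,\alpha,\beta),\qquad\alpha<\beta,\label{box}\\
\int_0^{2\pi}\Mas_\alpha(t)\,d\alpha&=\Theta(t).\label{mean}
\end{align}
\end{lemma}

\begin{proof}
Let $2\pi m_\alpha(t)$ be the right-hand side of \eqref{masf}. The branches $\arg_\alpha$ and $\arg_\beta$ differ, by $2\pi$, exactly on the arc $\alpha\le\vartheta<\beta$. Hence $m_\alpha(t)-m_\beta(t)=k(t,\alpha,\beta)$. If $e^{i\beta}\notin\Spec(Y_t)$, then $\arg_\beta$ agrees on the spectrum with a holomorphic branch of $-i\log$. The Cauchy integral formula and the cyclicity of the trace give
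\[
\frac{d}{dt}\tr\arg_\beta Y_t=-i\tr\big(\dot Y_tY_t^{-1}\big)=\tr Q_t.
\]
So $m_\beta$ is locally constant at such $t$. The $j$-th term in Definition \ref{def:mas} is therefore $m_\alpha(t_j)-m_\alpha(t_{j-1})$. Since $m_\alpha(0)=0$, this proves \eqref{masf}, the independence of the choices made, and \eqref{box}. Finally, for $0\le\vartheta<2\pi$,
\[
\int_0^{2\pi}\arg_\alpha e^{i\vartheta}\,d\alpha=0,\qquad
\int_0^{2\pi}|\arg_\alpha e^{i\vartheta}|\,d\alpha=2\vartheta(2\pi-\vartheta)\le C|e^{i\vartheta}-1|.
\]
Thus \eqref{mean} follows from \eqref{masf} by Fubini's theorem.
\end{proof}

\subsection{Shrinking domains and the index formula.}

\begin{hypothesis}\label{hyp:X}
The operators $X_1,X_2\in\cB(\cH)$ are self-adjoint, and $K=i[X_1,X_2]$ belongs to $\cB_1(\cH)$. The domain $\Omega\subset\R^2$ is bounded, simply connected and has $C^\infty$ boundary.
\end{hypothesis}

We fix a conformal map $F:\bD\to\Omega$. By Theorem \ref{thm:dom} it extends to a diffeomorphism of the closures. Put
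\[
F_t(y)=F(ty),\qquad\Omega_t=F_t(\bD),\qquad\gamma(t,\theta)=F(te^{i\theta}),\qquad0\le t\le1.
\]
Define unitary operators $W(t,\theta)$ by $W(0,0)=I$ and
\[
\partial_tW(t,0)=iX\big(\partial_t\gamma(t,0)\big)W(t,0),\qquad
\partial_\theta W(t,\theta)=iX\big(\partial_\theta\gamma(t,\theta)\big)W(t,\theta),
\]
and let $Y_t=W(t,2\pi)^*W(t,0)$.

\begin{lemma}\label{lem:transport}
Assume Hypothesis \ref{hyp:X}. Then $Y_t$ satisfies Hypothesis \ref{hyp:Y}, and $\Theta(1)=|\Omega|\tr K$.
\end{lemma}

\begin{proof}
Let $\rho=\det(\partial_t\gamma,\partial_\theta\gamma)=t|F'(te^{i\theta})|^2$ and $E=W^*\big(\partial_t-iX(\partial_t\gamma)\big)W$. Then $E(t,0)=0$. In $\partial_\theta E$ the terms with $\partial_t\partial_\theta\gamma$ cancel, and we obtain
\[
\partial_\theta E=W^*\big[X(\partial_t\gamma),X(\partial_\theta\gamma)\big]W=-i\rho\,W^*KW.
\]
Hence $E(t,2\pi)=-iQ_t$ with $Q_t=\int_0^{2\pi}\rho\,W^*KW\,d\theta$. Write $W_0=W(t,0)$, $W_1=W(t,2\pi)$ and $b=iX(\partial_t\gamma(t,0))=-b^*$. We have shown that $\dot W_0=bW_0$ and $\dot W_1=bW_1-iW_1Q_t$, so $\dot Y_t=iQ_tY_t$. Moreover, $Y_0=I$ because $\gamma(0,\cdot)$ is constant, and $\int_0^1\tr Q_t\,dt=\tr K\iint\rho\,dt\,d\theta=|\Omega|\tr K$.
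\end{proof}

Next, we introduce the boundary conditions. Consider the operator
\[
\cD_t=-i\partial_\theta-X\big(\partial_\theta\gamma(t,\theta)\big)\quad\text{in }L^2(\bT;\cH).
\]
Its form $\fb_t(\psi)=\int_0^{2\pi}\langle\cD_t\psi,\psi\rangle\,d\theta$ is continuous on $H^{1/2}(\bT;\cH)$. Put
\[
H_{t,\alpha}=(2\pi)^{-1}\arg_\alpha Y_t,\qquad U_{t,\alpha}(\theta)=W(t,\theta)e^{i\theta H_{t,\alpha}}.
\]
Since $W(t,2\pi)Y_t=W(t,0)$, the unitary valued function $U_{t,\alpha}$ is smooth and periodic. It satisfies
\begin{equation}\label{gauge}
U_{t,\alpha}^*\cD_tU_{t,\alpha}=-i\partial_\theta+H_{t,\alpha}.
\end{equation}
Let $H^{1/2}_\pm$ consist of the functions in $H^{1/2}(\bT;\cH)$ of the form $\sum_{\pm l\ge1}\phi_le^{il\theta}$, and set
\[
\cY^\pm_{t,\alpha}=U_{t,\alpha}H^{1/2}_\pm.
\]
The eigenvalues of $H_{t,\alpha}$ lie in $[\frac\alpha{2\pi}-1,\frac\alpha{2\pi})$. So, by \eqref{gauge}, $\cY^+_{t,\alpha}$ and $\cY^-_{t,\alpha}$ are the intersections of $H^{1/2}$ with the spectral subspaces of $\cD_t$ for the intervals $[\frac\alpha{2\pi},\infty)$ and $(-\infty,\frac\alpha{2\pi}-1)$. In particular, there is $c_\alpha>0$ such that
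\begin{equation}\label{sign}
\pm\fb_t(\psi)\ge c_\alpha\|\psi\|^2_{L^2(\bT;\cH)},\qquad\psi\in\cY^\pm_{t,\alpha}.
\end{equation}

Let $\nabla_j=D_j-X_j$. For $\psi\in H^1(\Omega;\cH)$ we regard the trace of $\psi$ as a function on $\bT$ by means of $\gamma(1,\cdot)$, and we write $\fb(\psi)$ for the value of $\fb_1$ on it. Let $\cX^\pm_\alpha$ be the space of all $\psi\in H^1(\Omega;\cH)$ with trace in $\cY^\pm_{1,\alpha}$.

\begin{theorem}\label{thm:abs}
Assume Hypothesis \ref{hyp:X}.

(i) Fix a sign. Let $\cZ,T\in\cB(\cH)$, where $T$ is compact and $\pm\Im\cZ\ge cI$ for some $c>0$. Then, for each $\alpha\in(0,2\pi)$, the operator
\[
\nabla_2+\cZ\nabla_1+T:\ \cX^\pm_\alpha\to L^2(\Omega;\cH)
\]
is Fredholm, and its index is $\pm\Mas_\alpha$.

(ii) One has $\int_0^{2\pi}\Mas_\alpha\,d\alpha=|\Omega|\tr K$.
\end{theorem}

We prepare the proof with three lemmas. Since the $X_j$ are self-adjoint,
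\begin{equation}\label{leib}
\partial_j\langle\phi,\psi\rangle=i\langle\nabla_j\phi,\psi\rangle-i\langle\phi,\nabla_j\psi\rangle.
\end{equation}
Thus Stokes' theorem gives
\begin{multline}\label{stokes}
\oint_{\partial\Omega}\langle\phi_1,\psi\rangle\,dx_1+\langle\phi_2,\psi\rangle\,dx_2\\
=i\int_\Omega\big(\langle\nabla_1\phi_2-\nabla_2\phi_1,\psi\rangle-\langle\phi_2,\nabla_1\psi\rangle+\langle\phi_1,\nabla_2\psi\rangle\big)\,dx.
\end{multline}
Taking $\phi_j=\nabla_j\psi$ for smooth $\psi$, and then using density, we obtain
\begin{equation}\label{green}
\fb(\psi)=\int_\Omega\big(\langle K\psi,\psi\rangle+\omega(\nabla\psi)\big)\,dx,\qquad\psi\in H^1(\Omega;\cH).
\end{equation}

To shrink the domain, we pull everything back to $\bD$ by $F_t$. Let $\nabla^t_j=D_j-X(\partial_jF_t)$, so that $i[\nabla_1^t,\nabla_2^t]=|F_t'|^2K$. Formulas \eqref{leib} and \eqref{green} hold on $\bD$ with $\nabla^t$, $\fb_t$, $|F_t'|^2K$ in place of $\nabla$, $\fb$, $K$. Denote by $\cL^\pm_{t,\alpha}$ the operator $\nabla_2^t\pm i\nabla_1^t$, acting from the space of $\psi\in H^1(\bD;\cH)$ with trace in $\cY^\pm_{t,\alpha}$ into $L^2(\bD;\cH)$.

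\begin{lemma}\label{lem:semi}
The operators in Theorem \ref{thm:abs} (i) and the operators $\cL^\pm_{t,\alpha}$, $0\le t\le1$, have closed range and finite dimensional kernel.
\end{lemma}

\begin{proof}
By Rellich's theorem and approximation by finite rank operators, multiplication by a compact operator in $\cH$ is compact from $H^1(\Omega;\cH)$ to $L^2(\Omega;\cH)$. So we may assume that $T=0$. Let $\psi\in\cX_\alpha^\pm$ and $f=\nabla_2\psi+\cZ\nabla_1\psi$. Pointwise,
\[
\mp\omega(\nabla\psi)=\pm2\Im\langle\cZ\nabla_1\psi,\nabla_1\psi\rangle\mp2\Im\langle f,\nabla_1\psi\rangle\ge c'|\nabla\psi|^2-C|f|^2
\]
with some $c'>0$. Now \eqref{green} and \eqref{sign} give
\[
c'\|\nabla\psi\|^2_{L^2(\Omega)}+c_\alpha\|\psi\|^2_{L^2(\bT)}\le C\|f\|^2_{L^2(\Omega)}+\big\||K|^{1/2}\psi\big\|^2_{L^2(\Omega)}.
\]
By \eqref{leib} we have $\big|\partial_j|\psi|\big|\le|\nabla_j\psi|$. So Friedrichs' inequality for the scalar function $|\psi|$ shows that the left-hand side controls $\|\psi\|^2_{L^2(\Omega)}$. Since the $X_j$ are bounded, it also controls $\|\psi\|^2_{H^1(\Omega)}$. The map $\psi\mapsto|K|^{1/2}\psi$ is compact from $H^1$ to $L^2$, and Theorem \ref{thm:fred} applies. The argument for $\cL^\pm_{t,\alpha}$ is the same.
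\end{proof}

Thus the indices of these operators are defined, with values in $\Z\cup\{-\infty\}$.

\begin{lemma}\label{lem:const}
The quantity $\ind\cL^\pm_{t,\alpha}\mp\Mas_\alpha(t)$ does not depend on $\alpha$ or $t$.
\end{lemma}

\begin{proof}
Let $\alpha<\beta$. By \eqref{gauge}, each of the intervals $[\frac\alpha{2\pi},\frac\beta{2\pi})$ and $[\frac\alpha{2\pi}-1,\frac\beta{2\pi}-1)$ contains $k=k(t,\alpha,\beta)$ eigenvalues of $\cD_t$, with smooth eigenfunctions. Hence the inclusions $\cY^+_{t,\beta}\subset\cY^+_{t,\alpha}$ and $\cY^-_{t,\alpha}\subset\cY^-_{t,\beta}$ have codimension $k$. The trace map is onto $H^{1/2}$, so $\ind\cL^\pm_{t,\alpha}-\ind\cL^\pm_{t,\beta}=\pm k$. By \eqref{box}, our quantity is independent of $\alpha$.

Now fix $t_0$ and choose $\alpha$ with $e^{i\alpha}\notin\Spec(Y_{t_0})$. For $t$ near $t_0$, the index $\Mas_\alpha(t)$ is constant, and $U_{t,\alpha}$ depends continuously on $t$ in $C^1(\bT;\cB(\cH))$. Let $p_\pm$ be the orthogonal projection in $H^{1/2}(\bT;\cH)$ with kernel $H^{1/2}_\pm$. The operator
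\[
\psi\mapsto\big((\nabla_2^t\pm i\nabla_1^t)\psi,\ p_\pm U_{t,\alpha}^*\psi|_{\bT}\big)
\]
acts from $H^1(\bD;\cH)$ into the fixed space $L^2(\bD;\cH)\oplus p_\pm H^{1/2}$ and is norm continuous in $t$. Its second component is surjective, and the kernel of this component is the domain of $\cL^\pm_{t,\alpha}$. So it is semi-Fredholm and has the same index as $\cL^\pm_{t,\alpha}$. By Theorem \ref{thm:fred}, this index is constant near $t_0$.
\end{proof}

\begin{lemma}\label{lem:zero}
The operators $\cL^\pm_{0,\alpha}$ are invertible.
\end{lemma}

\begin{proof}
For $t=0$ we have $U_{0,\alpha}=I$, $\nabla_2^0-i\nabla_1^0=-2\bar\partial$ and $\nabla_2^0+i\nabla_1^0=2\partial$. Expanding in a basis of $\cH$, we may assume that $\cH=\C$. The Cauchy transform maps $L^2(\bD)$ boundedly into $H^1(\bD)$ and is a right inverse of $\bar\partial$. Its values are holomorphic outside $\overline\bD$ and vanish at infinity, so their traces lie in $H^{1/2}_-$. A holomorphic function in $\bD$ with trace in $H^{1/2}_-$ is zero. Thus $\cL^-_{0,\alpha}$ is invertible. For $\cL^+_{0,\alpha}$, take complex conjugates.
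\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
{\it (i)} By Lemma \ref{lem:semi} and Theorem \ref{thm:fred}, the index does not change if we remove $T$ and deform $\cZ$ linearly to $\pm iI$. Since $F$ is conformal,
\[
(\nabla^1_2+i\nabla^1_1)(\psi\circ F)=F'\cdot\big((\nabla_2+i\nabla_1)\psi\big)\circ F,
\]
and the same holds for the minus sign with $\overline{F'}$ in place of $F'$. So the index equals $\ind\cL^\pm_{1,\alpha}$. By Lemmas \ref{lem:const} and \ref{lem:zero}, it equals $\pm\Mas_\alpha$ and, in particular, is finite.

{\it (ii)} Combine \eqref{mean} with Lemma \ref{lem:transport}.
\end{proof}

\section{Applications}

\subsection{Elliptic systems with Dirichlet boundary conditions.}

\begin{hypothesis}\label{hyp:a}
Let $a(\xi)=A(\xi)+B(\xi)+V$, where
\[
A(\xi)=A_{11}\xi_1^2+A_{12}\xi_1\xi_2+A_{22}\xi_2^2,\qquad B(\xi)=B_1\xi_1+B_2\xi_2,
\]
and all coefficients are Hermitian $m\times m$ matrices. Assume that $A(\xi)>0$ for all $\xi\in\R^2\setminus\{0\}$.
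\end{hypothesis}

For an open set $\Omega$ of finite area, the form $(2\pi)^{-2}\int\langle a(\xi)\widehat u,\widehat u\rangle\,d\xi$ on $H^1_0(\Omega;\C^m)$ is closed and bounded below. It defines the Dirichlet realization of $a(D)$, which has discrete spectrum. Let $N^D_\Omega(\lambda)$ be the number of its eigenvalues not exceeding $\lambda$. The function $\cN$ in \eqref{ids} is continuous, because $\det(a(\xi)-\lambda)\ne0$ for almost all $\xi$.

Let $\lambda>\lambda_*$, and choose $\xi_0$ with $M_0=\lambda-a(\xi_0)>0$. The substitution $u\mapsto e^{i\xi_0\cdot x}M_0^{-1/2}u$ turns $a(\xi)-\lambda$ into $M_0^{-1/2}(a(\xi+\xi_0)-\lambda)M_0^{-1/2}$. It changes neither the Morse index nor the integral in \eqref{ids}. Renaming the coefficients, we may therefore work with the symbol
\begin{equation}\label{P}
P(\xi)=A(\xi)+B(\xi)-I,\qquad\cN(\lambda)=\frac1{4\pi^2}\int_{\R^2}n_-\big(P(\xi)\big)\,d\xi.
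\end{equation}

\begin{lemma}\label{lem:fact}
There are $m\times m$ matrices $L_1,L_2,S$ such that $L_2$ is invertible, the spectrum of $Z=L_2^{-1}L_1$ lies in the open upper half-plane, and, for $\xi\in\R^2$,
\begin{equation}\label{fact}
A(\xi)=L(\xi)^*L(\xi),\qquad B(\xi)=SL(\xi)+L(\xi)^*S^*.
\end{equation}
If $B=0$, then $S=0$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:FR}, applied to $A(1,p)$, gives $L_1$ and $L_2$. The real linear map $S\mapsto(SL_j+L_j^*S^*)_{j=1,2}$ acts into the space of pairs of Hermitian matrices, and both spaces have real dimension $2m^2$. If $S$ lies in its kernel, then $E=SL_2$ satisfies $E^*=-E$ and $EZ=Z^*E$. The spectra of $Z$ and $Z^*$ are disjoint, so $E=0$. Hence the map is bijective.
\end{proof}

By \eqref{fact} and Plancherel's theorem, the form of $P(D)$ is the restriction to $H^1_0(\Omega;\C^m)$ of
\begin{equation}\label{q}
q(u)=\int_\Omega\big(|L(D)u+S^*u|^2-|u|^2-|S^*u|^2\big)\,dx,\qquad u\in H^1(\Omega;\C^m).
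\end{equation}

We now construct the operators $X_1,X_2$. For $p\in\R$, put $\ell(p)=L_1+pL_2$ and $\kappa(p)=S^*\ell(p)^{-1}$. Consider the Hermitian $2m\times2m$ matrices
\[
M(p)=M_1+pM_2=\begin{pmatrix}B(1,p)&\ell^*\\ \ell&0\end{pmatrix},\qquad
R(p)=M(p)^{-1}=\begin{pmatrix}0&\ell^{-1}\\ (\ell^*)^{-1}&-\kappa-\kappa^*\end{pmatrix}.
\]
The formula for $R$ follows from \eqref{fact}. Note that $R(p)=O(|p|^{-1})$ at infinity. Let $\Xi_1$ and $\Xi_2$ be the operators of multiplication by $R(p)$ and $pR(p)$ in $L^2(\R;\C^{2m})$. They are bounded, self-adjoint and commute. Let $\cH\subset L^2(\R;\C^{2m})$ be the Hardy space of the upper half-plane, and let $\Pi$ be the orthogonal projection onto it. We define $X_j\in\cB(\cH)$ and $\Phi:\cH\to\C^m$ by
\[
X_j=\Pi\,\Xi_j\big|_{\cH},\qquad(\Phi^*c)(p)=(2\pi)^{-1/2}\big(\ell(p)^{-1}c,\,-\kappa(p)c\big),\quad c\in\C^m.
\]
Here $\Phi^*c\in\cH$, since $\ell^{-1}$ has no poles in the closed upper half-plane. Finally, we put
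\[
C_1=i\Phi^*L_2,\qquad C_2=-i\Phi^*L_1.
\]

\begin{lemma}\label{lem:pair}
The following relations hold:
\begin{align}
i[X_1,X_2]&=\Phi^*\Phi,\label{R1}\\
X_1\Phi^*L_1+X_2\Phi^*L_2&=-\Phi^*S^*,\label{R2}\\
2\Im\langle C_2c,C_1c\rangle&=-|c|^2-|S^*c|^2,\qquad c\in\C^m,\label{R3}\\
\tr\Phi^*\Phi&=2\pi\cN(\lambda).\label{R4}
\end{align}
\end{lemma}

\begin{proof}
Closing the contour in the upper half-plane, we find that
\begin{equation}\label{pv}
\mathrm{p.v.}\int_\R\ell^{-1}L_2\,dp=\mathrm{p.v.}\int_\R L_2\ell^{-1}\,dp=-i\pi I.
\end{equation}
Define $J:\C^{2m}\to L^2(\R;\C^{2m})$ by $Jw=(2\pi)^{-1/2}R(\cdot)w$. Then $J(Sc,c)=\Phi^*c$. The function $J(c,0)=(2\pi)^{-1/2}(0,(\ell^*)^{-1}c)$ lies in the Hardy space of the lower half-plane, which is $\cH^\perp$. Therefore
\begin{equation}\label{PJ}
\Pi J(c_1,c_2)=\Phi^*c_2,\qquad c_1,c_2\in\C^m.
\end{equation}

{\it Proof of \eqref{R1}.} Suppose that $(1+|p|)h\in L^2$. The Cauchy integral formula for $\Pi$ gives $\Pi(ph)=p\,\Pi h+(2\pi i)^{-1}\int h\,dp$. Taking $h=Rg$ with $g\in L^2$, we get
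\[
\Pi g=\Pi(Mh)=M\,\Pi(Rg)+\frac{M_2}{2\pi i}\int_\R Rg\,dp.
\]
Multiplication by $R$ yields the first of the identities
\[
[\Pi,\Xi_1]=iJM_2J^*,\qquad[\Pi,\Xi_2]=-iJM_1J^*.
\]
The second follows from the first, because $pR=M_2^{-1}(I-M_1R)$ and $M_1RM_2=M_2RM_1$. Let $Eg\in\C^m$ be the first component of $J^*g$. By \eqref{PJ} and the block form of $M_j$,
\[
\Pi\,\Xi_j(I-\Pi)=\Pi[\Pi,\Xi_j]=C_jE,\qquad j=1,2.
\]
We have $EE^*=N$, where $N=(2\pi)^{-1}\int\ell^{-1}(\ell^*)^{-1}\,dp$. Since $\Xi_1$ and $\Xi_2$ commute,
\[
[X_1,X_2]=C_2NC_1^*-C_1NC_2^*=\Phi^*\big(L_2NL_1^*-L_1NL_2^*\big)\Phi.
\]
Substituting $L_1=\ell-pL_2$ under the integral and using \eqref{pv}, we obtain
\[
L_2NL_1^*-L_1NL_2^*=\frac1{2\pi}\int_\R\big(L_2\ell^{-1}-(L_2\ell^{-1})^*\big)\,dp=-iI.
\]

{\it Proof of \eqref{R2}.} Write $\Sigma c=(c,-S^*c)$, so that $\Phi^*c=(2\pi)^{-1/2}\Sigma\ell^{-1}c$. Then
\[
\Xi_1\Phi^*L_1c+\Xi_2\Phi^*L_2c=(2\pi)^{-1/2}R\,\Sigma\,\ell^{-1}(L_1+pL_2)c=J\Sigma c.
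\]
It remains to apply $\Pi$ and use \eqref{PJ}.

{\it Proof of \eqref{R3}.} Since $\ell^{-1}L_1c=c-p\,\ell^{-1}L_2c$ and $p$ is real, \eqref{pv} gives
\[
2\Im\langle C_2c,C_1c\rangle=-2\Im\langle\Phi^*L_1c,\Phi^*L_2c\rangle
=-\frac1\pi\int_\R\Im\langle\Sigma c,\Sigma\ell^{-1}L_2c\rangle\,dp=-|\Sigma c|^2.
\]

{\it Proof of \eqref{R4}.} The matrix $M(p)$ is invertible, and its form vanishes on a subspace of dimension $m$. So exactly $m$ of its eigenvalues $\sigma_1,\dots,\sigma_{2m}$ are negative. For real $r\ne0$, the Schur complement of the lower right block $-I$ in $rM(p)-I$ is $P(r,rp)$. Hence
\[
n_-\big(P(r,rp)\big)=n_-\big(rM(p)-I\big)-m=\#\{j:0<r\sigma_j<1\}.
\]
In the coordinates $\xi=(r,rp)$ we have $d\xi=|r|\,dr\,dp$. With $|\cdot|_2$ denoting the Hilbert--Schmidt norm, we obtain
\[
\int_{\R^2}n_-\big(P(\xi)\big)\,d\xi=\frac12\int_\R\tr R(p)^2\,dp
=\int_\R\big(|\ell^{-1}|_2^2+|\kappa|_2^2+\Re\tr\kappa^2\big)\,dp.
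\]
The integral of $\tr\kappa^2$ vanishes by Cauchy's theorem. What remains is $2\pi\tr\Phi^*\Phi$, and \eqref{R4} follows from \eqref{P}.
\end{proof}

Thus $X_1,X_2$ satisfy Hypothesis \ref{hyp:X} with $K=\Phi^*\Phi$. The next identity links them with the form \eqref{q}.

\begin{lemma}\label{lem:key}
Let $\Omega$ be as in Hypothesis \ref{hyp:X}, $u\in H^1(\Omega;\C^m)$ and $\psi\in H^1(\Omega;\cH)$. Put $\eta_j=\nabla_j\psi-C_ju$ and
\[
\mathfrak c(u,\psi)=2\Re\oint_{\partial\Omega}\langle C_1u,\psi\rangle\,dx_1+\langle C_2u,\psi\rangle\,dx_2.
\]
Then
\begin{equation}\label{key}
q(u)=\mathfrak c(u,\psi)-\fb(\psi)+\int_\Omega\big(|L(D)u+S^*u-\Phi\psi|^2+\omega(\eta)\big)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=L(D)u+S^*u$. By the definition of $C_j$ and \eqref{R2},
\[
i(\nabla_1C_2u-\nabla_2C_1u)=\Phi^*L(D)u-(X_1\Phi^*L_1+X_2\Phi^*L_2)u=\Phi^*v.
\]
So \eqref{stokes} with $\phi_j=C_ju$ gives
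\[
\mathfrak c(u,\psi)=\int_\Omega\big(2\Re\langle v,\Phi\psi\rangle+2\Im\langle C_2u,\nabla_1\psi\rangle+2\Im\langle\nabla_2\psi,C_1u\rangle\big)\,dx.
\]
We subtract this from \eqref{green}, where $K=\Phi^*\Phi$, and expand $\omega(\eta)$. The result is
\[
\fb(\psi)-\mathfrak c(u,\psi)=\int_\Omega\big(|\Phi\psi|^2-2\Re\langle v,\Phi\psi\rangle+\omega(\eta)-2\Im\langle C_2u,C_1u\rangle\big)\,dx.
\]
By \eqref{R3}, the integrand equals $|v-\Phi\psi|^2+\omega(\eta)-\big(|v|^2-|u|^2-|S^*u|^2\big)$.
\end{proof}

We can now compare the Morse and Maslov indices.

\begin{proposition}\label{prop:D}
Let $\Omega$ be as in Hypothesis \ref{hyp:X}, and let $\Mas_\alpha$ be the Maslov index of the pair $X_1,X_2$. Then
\[
\Mor\big(q|_{H^1_0(\Omega;\C^m)}\big)\le\Mas_\alpha\quad\text{for every }\alpha\in(0,2\pi).
\]
\end{proposition}

\begin{proof}
Let $\cL=\nabla_2-i\nabla_1$ on $\cX^-_\alpha$. Suppose that $u\in H^1_0(\Omega;\C^m)$ and $\psi\in\cX_\alpha^-$ satisfy
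\begin{equation}\label{dbar}
\cL\psi=(C_2-iC_1)u.
\end{equation}
Then $\eta_2=i\eta_1$, so $\omega(\eta)=|\eta_1|^2+|\eta_2|^2$. Also, $\mathfrak c(u,\psi)=0$. Thus \eqref{key} and \eqref{sign} give
\begin{equation}\label{Dest}
q(u)\ge c_\alpha\|\psi\|^2_{L^2(\bT)}+\|\eta\|^2_{L^2(\Omega)}\ge0.
\end{equation}
Taking $u=0$, we see that every $\psi\in\ker\cL$ has zero trace and satisfies $\nabla\psi=0$. By \eqref{leib}, $|\psi|$ is constant, and so $\psi=0$. By Theorem \ref{thm:abs} (i), the range of $\cL$ therefore has codimension $\Mas_\alpha$. Consequently, \eqref{dbar} is solvable for all $u$ in a subspace of $H^1_0(\Omega;\C^m)$ of codimension at most $\Mas_\alpha$. On this subspace $q\ge0$ by \eqref{Dest}.
\end{proof}

\begin{theorem}\label{thm:D}
Assume Hypothesis \ref{hyp:a}, and let $\Omega\subset\R^2$ be a simply connected domain of finite area. Then
\[
N^D_\Omega(\lambda)\le|\Omega|\,\cN(\lambda)\quad\text{for all }\lambda\ge\lambda_*.
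\]
\end{theorem}

\begin{proof}
By the continuity of $\cN$, it suffices to bound the number $n$ of eigenvalues strictly below $\lambda$, for each $\lambda>\lambda_*$. After the normalization \eqref{P}, $n$ is the Morse index of $q$ on $H^1_0(\Omega;\C^m)$. By density, $q$ is negative definite on an $n$-dimensional subspace of $C_0^\infty(\Omega;\C^m)$. Let $F$ be a Riemann map of $\bD$ onto $\Omega$. For $r<1$ close to $1$, the functions in this subspace are supported in the smooth domain $\Omega'=F(r\bD)$. Proposition \ref{prop:D}, applied to $\Omega'$, gives $n\le\Mas_\alpha$ for all $\alpha$. Averaging over $\alpha$ and using Theorem \ref{thm:abs} (ii) and \eqref{R4}, we obtain
\[
n\le\frac{|\Omega'|}{2\pi}\tr\Phi^*\Phi=|\Omega'|\,\cN(\lambda)\le|\Omega|\,\cN(\lambda).\qedhere
\]
\end{proof}

\subsection{Elliptic systems with natural boundary conditions.}
The natural boundary condition depends on the energy density and not only on the symbol.

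\begin{hypothesis}\label{hyp:E}
Assume Hypothesis \ref{hyp:a} with $B=0$ and $V=0$. Let $\cE$ be a nonnegative Hermitian form on $\C^m\oplus\C^m$ such that $\cE(\xi_1c,\xi_2c)=\langle A(\xi)c,c\rangle$ for all $\xi\in\R^2$ and $c\in\C^m$.
\end{hypothesis}

In this case $\lambda_*=0$, and integration in polar coordinates gives
\begin{equation}\label{kappa}
\cN(\lambda)=\frac{\varkappa\lambda}{4\pi},\qquad\varkappa=\frac1{2\pi}\int_0^{2\pi}\tr A(\cos\theta,\sin\theta)^{-1}\,d\theta.
\end{equation}
Let $N^N_\Omega(\lambda)$ be the Morse index of the form $\int_\Omega(\cE(Du)-\lambda|u|^2)\,dx$ on $H^1(\Omega;\C^m)$. When the energy is coercive and $\Omega$ is bounded and Lipschitz, this is the number of eigenvalues below $\lambda$ for the natural boundary condition.

\begin{proposition}\label{prop:N}
Assume Hypothesis \ref{hyp:E} with $\cE$ positive definite. Let $\Omega$ be as in Hypothesis \ref{hyp:X}, and let $\lambda>0$. Then $\int_\Omega(\cE(Du)-\lambda|u|^2)\,dx\le0$ on a subspace of $H^1(\Omega;\C^m)$ of dimension at least $|\Omega|\,\cN(\lambda)$.
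\end{proposition}

\begin{proof}
Dividing $\cE$ by $\lambda$, we may assume that $\lambda=1$. We use the operators of Lemma \ref{lem:pair}, with $S=0$. Put $q_\cE(u)=\int_\Omega(\cE(Du)-|u|^2)\,dx$.

The Hermitian form $|L_1\zeta_1+L_2\zeta_2|^2-\cE(\zeta)$ vanishes on all pairs $\zeta=(\xi_1c,\xi_2c)$ with real $\xi$. So its diagonal blocks are zero and its off-diagonal block is skew-Hermitian. In other words,
\begin{equation}\label{G}
|L_1\zeta_1+L_2\zeta_2|^2-\cE(\zeta)=2\Im\langle G\zeta_2,\zeta_1\rangle
\end{equation}
for a Hermitian matrix $G$. The choice $\zeta=(c,-Zc)$ gives
\begin{equation}\label{diss}
2\Im\langle GZc,c\rangle=\cE(c,-Zc)>0,\qquad c\ne0.
\end{equation}
Hence $s\mapsto\langle Ge^{isZ}c,e^{isZ}c\rangle$ is strictly decreasing. It tends to zero as $s\to\infty$, so $G>0$.

Let $\widetilde\cH=\C^m\oplus\cH$, where $\C^m$ carries the scalar product $\langle G\cdot,\cdot\rangle$. Define
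\[
\widetilde X_j(u,\psi)=\big(G^{-1}C_j^*\psi,\ C_ju+X_j\psi\big),\qquad j=1,2.
\]
These operators are self-adjoint in $\widetilde\cH$ and differ from $0\oplus X_j$ by operators of finite rank. Therefore their commutator is of trace class, and
\begin{equation}\label{trN}
\tr\big(i[\widetilde X_1,\widetilde X_2]\big)=\tr\Phi^*\Phi=2\pi\cN(1).
\end{equation}
We mark with a tilde the objects of Section 2 that correspond to this pair. For $\Psi=(u,\psi)\in H^1(\Omega;\widetilde\cH)$, and with $\eta$ as in Lemma \ref{lem:key}, we have
\[
\widetilde\nabla_j\Psi=\big(D_ju-G^{-1}C_j^*\psi,\ \eta_j\big).
\]
The boundary form $\widetilde\fb(\Psi)$ is the sum of $\fb(\psi)-\mathfrak c(u,\psi)$ and of the term $\int_0^{2\pi}\langle-iG\partial_\theta u,u\rangle\,d\theta$. By \eqref{green} with $X_j=0$, and by \eqref{G}, the latter term equals
\[
\int_\Omega2\Im\langle GD_2u,D_1u\rangle\,dx=q(u)-q_\cE(u).
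\]
Thus \eqref{key} becomes
\begin{equation}\label{keyN}
q_\cE(u)=-\widetilde\fb(\Psi)+\int_\Omega\big(|L(D)u-\Phi\psi|^2+\omega(\eta)\big)\,dx.
\end{equation}

Consider on $\widetilde\cX^+_\alpha$ the operator
\[
\cL\Psi=\big(L_2^{-1}(L(D)u-\Phi\psi),\ \eta_2+i\eta_1\big)=\big(\widetilde\nabla_2+\cZ\widetilde\nabla_1+T\big)\Psi.
\]
Here $\cZ=Z\oplus iI$, and $T$ has finite rank. By \eqref{diss}, $\Im\cZ$ is uniformly positive in $\widetilde\cH$. So Theorem \ref{thm:abs} (i) gives $\dim\ker\cL\ge\widetilde\Mas_\alpha$. For $\Psi\in\ker\cL$ we have $\omega(\eta)=-|\eta_1|^2-|\eta_2|^2$, and \eqref{keyN} and \eqref{sign} give
\[
q_\cE(u)\le-c_\alpha\|\Psi\|^2_{L^2(\bT)}-\|\eta\|^2_{L^2(\Omega)}\le0.
\]
If $u=0$, this inequality shows that $\psi$ has zero trace and $\nabla\psi=0$, whence $\psi=0$. So the map $\Psi\mapsto u$ is injective on $\ker\cL$, and $q_\cE\le0$ on its range. Finally, by Theorem \ref{thm:abs} (ii) and \eqref{trN}, there is an $\alpha$ with $\widetilde\Mas_\alpha\ge|\Omega|\,\cN(1)$.
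\end{proof}

\begin{theorem}\label{thm:N}
Assume Hypothesis \ref{hyp:E}, and let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain. Then
\[
N^N_\Omega(\lambda)\ge|\Omega|\,\cN(\lambda)\quad\text{for all }\lambda>0.
\]
\end{theorem}

\begin{proof}
Replacing $\cE(\zeta)$ by $\cE(\zeta)+\varepsilon|\zeta|^2$ does not increase $N^N_\Omega$, and the constant $\varkappa$ in \eqref{kappa} is continuous as $\varepsilon\to0$. So we may assume that $\cE$ is positive definite. Let $0<\lambda'<\lambda$, and let $\Omega^{(n)}\supset\Omega$ be the smooth domains of Theorem \ref{thm:dom} (ii). By Proposition \ref{prop:N}, there is a subspace of $H^1(\Omega^{(n)};\C^m)$ of dimension at least $|\Omega|\,\cN(\lambda')$ on which
\[
\int_{\Omega^{(n)}}\cE(Du)\,dx\le\lambda'\|u\|^2_{L^2(\Omega^{(n)})}.
\]
On this subspace the Sobolev and H\"older inequalities give
\[
\|u\|^2_{L^2(\Omega^{(n)}\setminus\Omega)}\le C\,|\Omega^{(n)}\setminus\Omega|^{1/2}\,\|u\|^2_{L^2(\Omega^{(n)})},
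\]
with $C$ independent of $n$. For large $n$ it follows that $\int_\Omega\cE(Du)\,dx<\lambda\|u\|^2_{L^2(\Omega)}$ for every nonzero $u$ in the subspace. Hence $N^N_\Omega(\lambda)\ge|\Omega|\,\cN(\lambda')$. Now let $\lambda'\to\lambda$.
\end{proof}

\subsection{The Lam\'e and Stokes operators.}
Consider a homogeneous planar elastic body of unit density. Its real stiffness tensor $c_{jklr}$ has the usual symmetries and is positive definite on symmetric matrices. The energy density $\sum c_{jklr}\,\partial_ku_j\,\overline{\partial_ru_l}$ satisfies Hypothesis \ref{hyp:E} with $A(\xi)_{jl}=\sum_{k,r}c_{jklr}\xi_k\xi_r$. Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the clamped body, and let $\mu_1\le\mu_2\le\dots$ be those of the traction free body. On a bounded Lipschitz domain the latter spectrum is discrete by Korn's inequality. Theorems \ref{thm:D} and \ref{thm:N} give the following result.

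\begin{corollary}\label{cor:el}
Let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain, and let $\varkappa$ be given by \eqref{kappa}. Then
\[
\mu_{k+1}\le\frac{4\pi k}{\varkappa|\Omega|}\le\lambda_k,\qquad k=1,2,\dots
\]
For an isotropic body with shear speed $c_s$ and pressure speed $c_p$, one has $\varkappa=c_s^{-2}+c_p^{-2}$.
\end{corollary}

\begin{remark}\label{rem:disk}
In the isotropic case, the Dirichlet form is
\begin{equation}\label{lame}
c_s^2\sum_j\|\partial_ju\|^2+(c_p^2-c_s^2)\|\operatorname{div}u\|^2.
\end{equation}
One might hope to bound its counting function by $N_\Delta(\lambda/c_s^2)+N_\Delta(\lambda/c_p^2)$, where $N_\Delta$ is that of the Dirichlet Laplacian. This is false. Let $\Omega=\bD$, let $\Lambda_1,\Lambda_2$ be the first two eigenvalues of the Laplacian, and let $\varphi$ be its ground state. On the two dimensional space $\{\varphi c:c\in\C^2\}$, the Rayleigh quotient of \eqref{lame} equals $\lambda=\frac12(c_s^2+c_p^2)\Lambda_1$. Thus $N^D_\bD(\lambda)\ge2$. Since $\Lambda_2>\frac52\Lambda_1$, the sum above equals $1$ whenever $c_s<c_p\le2c_s$.
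\end{remark}

We conclude with a three dimensional result. The passage to products is in the spirit of \cite{La97}, but here the variables do not separate into scalar problems.

\begin{theorem}\label{thm:prism}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area, $O=\Omega\times(0,h)$, and $c_p\ge c_s>0$. The counting function of the form \eqref{lame} on $H^1_0(O;\C^3)$ satisfies
\begin{equation}\label{debye}
N^D_O(\lambda)\le\frac{|O|}{6\pi^2}\Big(\frac2{c_s^3}+\frac1{c_p^3}\Big)\lambda^{3/2},\qquad\lambda>0.
\end{equation}
The Stokes operator on $O$, with unit viscosity and the no-slip condition, has at most $|O|\lambda^{3/2}/(3\pi^2)$ eigenvalues not exceeding $\lambda$.
\end{theorem}

\begin{proof}
For $\tau\in\R$ put $\zeta=(\xi_1,\xi_2,\tau)^\top$ and
\[
a_\tau(\xi)=c_s^2|\zeta|^2I+(c_p^2-c_s^2)\zeta\zeta^\top.
\]
This symbol satisfies Hypothesis \ref{hyp:a} with $m=3$. Its eigenvalues are $c_s^2|\zeta|^2$, which is double, and $c_p^2|\zeta|^2$. Hence $\lambda_*=c_p^2\tau^2$, and the density of states is
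\[
\cN_\tau(\lambda)=\frac1{4\pi}\Big(2\big(\lambda c_s^{-2}-\tau^2\big)_++\big(\lambda c_p^{-2}-\tau^2\big)_+\Big).
\]
Let $N_\tau$ be the Dirichlet counting function of $a_\tau(D)$ on $\Omega$. We claim that $N_\tau(\lambda)\le|\Omega|\,\cN_\tau(\lambda)$ for all $\tau$ and all $\lambda>0$. If $\lambda\ge c_p^2\tau^2$, this is Theorem \ref{thm:D}. If $\lambda<c_s^2\tau^2$, then $N_\tau(\lambda)=0$. In the remaining case, replace $c_p^2$ by the smaller number $\lambda/\tau^2$. This lowers the form, leaves $\cN_\tau(\lambda)$ unchanged, and makes $\lambda_*=\lambda$, so Theorem \ref{thm:D} applies again.

Fix $\theta\in[0,1)$ and put $\tau_l=2\pi(l+\theta)/h$. We expand $u\in H^1_0(O;\C^3)$ in the quasi-periodic basis $h^{-1/2}e^{i\tau_lx_3}$, $l\in\Z$. The coefficients lie in $H^1_0(\Omega;\C^3)$, and \eqref{lame} becomes the sum of the forms of $a_{\tau_l}(D)$. By the min-max principle,
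\[
N^D_O(\lambda)\le\sum_{l\in\Z}N_{\tau_l}(\lambda)\le|\Omega|\sum_{l\in\Z}\cN_{\tau_l}(\lambda).
\]
Integration over $\theta$ gives $N^D_O(\lambda)\le(2\pi)^{-1}|O|\int_\R\cN_\tau(\lambda)\,d\tau$, which is \eqref{debye}. For every $c_p$, the Stokes form is the restriction of \eqref{lame}, with $c_s=1$, to divergence free fields. So its counting function also obeys \eqref{debye}, and we let $c_p\to\infty$.
\end{proof}

\appendix
\section{Auxiliary results}\label{app}

The first result is the matrix Fej\'er--Riesz theorem for the real line, in degree two.

\begin{theorem}[\cite{GLR}, Chapter 12]\label{thm:FR}
Let $A(p)$ be a quadratic polynomial with Hermitian $m\times m$ coefficients. Assume that its leading coefficient and all its values on $\R$ are positive definite. Then
\[
A(p)=(L_1+pL_2)^*(L_1+pL_2),\qquad p\in\R,
\]
where $L_2$ is invertible and $\det(L_1+pL_2)\ne0$ for $\Im p\ge0$.
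\end{theorem}

\begin{theorem}[\cite{H85}, Section 19.1; \cite{Ka}, Section IV.5]\label{thm:fred}
Let $\cL$ be a bounded operator between Hilbert spaces. If $\|x\|\le C(\|\cL x\|+\|Tx\|)$ for some compact operator $T$, then $\cL$ has closed range and finite dimensional kernel. The operators with these two properties form an open set, which is stable under compact perturbations. The index $\dim\ker\cL-\dim\operatorname{coker}\cL\in\Z\cup\{-\infty\}$ is locally constant on this set.
\end{theorem}

\begin{theorem}\label{thm:dom}
(i) {\rm(\cite{Po}, Theorems 3.5 and 3.6)} A conformal map of $\bD$ onto a domain bounded by a $C^\infty$ Jordan curve extends to a $C^\infty$ diffeomorphism of the closures.

(ii) {\rm(\cite{Ve}, Theorem 1.12, in its exterior version)} Let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain. There are bounded $C^\infty$ domains $\Omega^{(n)}\supset\Omega$, with boundaries homeomorphic to $\partial\Omega$ and with uniformly bounded Lipschitz character, such that $|\Omega^{(n)}\setminus\Omega|\to0$. In particular, they are simply connected, and the embeddings $H^1(\Omega^{(n)})\subset L^4(\Omega^{(n)})$ have uniformly bounded norms.
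\end{theorem}

\end{document}
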